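\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\Jh}{\widehat{\mathbf{J}}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Hm}{\mathbf{H}}
\newcommand{\Xm}{\mathbf{X}}
\newcommand{\Sm}{\mathbf{S}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\newcommand{\en}[1]{\|#1\|_2}
\newcommand{\op}[1]{\|#1\|_{\mathrm{op}}}
\newcommand{\Lp}[2]{\|#1\|_{L^{#2}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\tho}{\widehat{\tau}^{\,\mathrm{HO}}_n}

\title{\bf A linear sample size suffices for propensity weighting:\\ High-order bias correction and minimax limits}
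\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the propensity score follows a logistic model in $d$ covariates and that the outcome regression is arbitrary. Existing bias corrections of the inverse propensity weighting (IPW) estimator give $\sqrt n$-consistency for the average treatment effect when $n\gtrsim d^{3/2}$. Su, Mou, Ding and Wainwright conjectured that $n\gtrsim d$ is enough, up to logarithmic factors. We prove this conjecture with no logarithmic factor and no strict overlap assumption. Our estimator has the classical linear expansion of IPW, with a remainder of order $\sqrt{d/n}$ that no estimator can improve. It is therefore asymptotically normal whenever $d=o(n)$. We also show that $\sqrt n$-consistency is impossible when $d\ge(1+\epsilon)n$, and that uniformly consistent estimation is possible exactly when $d\le n^{1+o(1)}$. The upper bounds come from comparing $U$-statistics of growing order with complex Gaussian perturbations of the estimating equation.
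\end{abstract}

\section{Introduction}

An observational study records covariates $X\in\R^d$, a treatment $A\in\{0,1\}$ and an outcome $Y=Y(A)$, where $Y(0)$ and $Y(1)$ are the potential outcomes. From $n$ independent copies of $Z=(X,A,Y)$, one wants to estimate the average treatment effect (ATE) $\tau^*=\E[Y(1)-Y(0)]$. We assume unconfoundedness~\cite{RR83}, meaning that $(Y(0),Y(1))$ is independent of $A$ given $X$. In terms of the propensity score $\pi^*(x)=\P(A=1\mid X=x)$, we then have
\begin{equation}\label{eq:ident}
\tau^*=\E\Big[\frac{AY}{\pi^*(X)}-\frac{(1-A)Y}{1-\pi^*(X)}\Big].
\end{equation}
The IPW estimator is the sample version of~\eqref{eq:ident} with a fitted propensity score. It needs no model for the outcome. In fixed dimension, its asymptotic variance is at most that of the oracle that uses $\pi^*$ itself~\cite{RMN92,HIR03}.

Su, Mou, Ding and Wainwright~\cite{SMDW} studied how far this property extends when $\pi^*$ is logistic and $d$ grows. They showed that IPW has a bias of order $d/n$, so that it needs $n\gtrsim d^2$. By estimating this bias, they lowered the requirement to $n\gtrsim d^{3/2}$, up to logarithmic factors. Lin et al.~\cite{LSMDW} later reached the same exponent with the jackknife. We know of no better guarantee for this model. The paper~\cite{SMDW} ends by asking for the optimal threshold, and conjectures that it is linear in $d$ up to logarithmic factors. We address two questions:
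\begin{itemize}
\item Can the classical behavior of IPW be recovered when $n$ is only linear in $d$?
\item How accurately can the ATE be estimated when $d$ exceeds $n$?
\end{itemize}

Theorem~\ref{thm:main} answers the first question affirmatively. We construct an estimator whose $\sqrt n$-rescaled error equals the usual linear term plus a remainder of order $\sqrt{d/n}$, for all $d$ up to a constant multiple of $n$. The order of the remainder is optimal, and a randomized version of the estimator runs in polynomial time. Theorem~\ref{thm:minimax} treats the second question. For $d\ge(1+\epsilon)n$, the minimax error is polynomially larger than $n^{-1/2}$, and it equals $n^{-\Theta(1/\log(2+d/n))}$ up to constant factors.

Correcting bias by $U$-statistics goes back to the higher-order influence functions of Robins et al.~\cite{RLTV08}; see also~\cite{ZLZ21,KL26} for smooth functionals and~\cite{ZLZ26} for implicitly defined treatment effects. Our correction is in the spirit of Bonhomme et al.~\cite{BJNW26}, who build orthogonal moments of any given order from several copies of the data and a preliminary inverse Jacobian. To approach $d\asymp n$, the order must grow like $\log n$, and the existing analyses then lose logarithmic factors. For bilinear forms in an inverse Gram matrix, the papers~\cite{LMNR17,LLGL26} require $d\lesssim n/\log^3n$. Chang and Kuchibhotla~\cite{CK26} develop a general theory in Banach spaces, and require $d\log^2(en)=o(n)$ for precision matrices and linear regression, under weaker moment conditions than ours. Our problem involves a nonlinear estimating equation, and our variance bound (Lemma~\ref{lem:fock}) loses no logarithm.

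Other high-dimensional results use additional structure, such as a sparse propensity score~\cite{WS20}, or a Gaussian-type design together with an outcome model~\cite{CW23,CLM24}. For linear regression with unknown covariance and $d>n$, polynomial approximation estimators appear in~\cite{KV18,CLM24}, and impossibility results appear in~\cite{VG18,Lu26}. In particular, Lu~\cite{Lu26} finds the exact minimax exponent for a regression coefficient when $d/n$ is bounded and stays above one, and shows that the parametric rate fails there. Our lower bound is a counterpart for binary treatments. It does not identify the exact exponent, but it allows $d/n$ to be unbounded.

Section~\ref{sec:setup} fixes the model and Section~\ref{sec:main} states the results. Section~\ref{sec:disc} discusses what remains open. The two theorems are proved in Section~\ref{sec:proofs}, and the remaining proofs are in the appendices.

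\section{Background and set-up}\label{sec:setup}

We write $c,C$ for positive universal constants that may change from line to line; a subscript indicates dependence on a parameter. The pairing $\ip{x}{y}=x^\top y$ is bilinear, also for complex vectors.

\subsection{The logistic model and the linear term}

Let $\pi(x;\beta)=(1+e^{-\ip{x}{\beta}})^{-1}$. Throughout, $\pi^*=\pi(\cdot\,;\beta^*)$ for some $\beta^*\in\R^d$. The law of $X$ and the regression $\mu^*(x,a)=\E[Y(a)\mid X=x]$ are unknown. Define
\[
\J=\E\big[\pi^*(X)(1-\pi^*(X))XX^\top\big],\qquad
\theta=\E\big[\{(1-\pi^*(X))\mu^*(X,1)+\pi^*(X)\mu^*(X,0)\}X\big].
\]
The influence function of IPW with a maximum likelihood fit is
\begin{equation}\label{eq:W}
W(z)=\frac{ay}{\pi^*(x)}-\frac{(1-a)y}{1-\pi^*(x)}-\tau^*-(a-\pi^*(x))\,\theta^\top\J^{-1}x .
\end{equation}
We set $\bar W_n=n^{-1/2}\sum_{i=1}^nW(Z_i)$ and $\bar v^2=\E[W(Z)^2]$. These are the leading term and the variance in~\cite{SMDW}. By Proposition~1 of that paper, $\bar v^2$ is smaller than the variance of the oracle by $\theta^\top\J^{-1}\theta$.

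\subsection{Assumptions for analysis}

We use the tail and curvature conditions of~\cite{SMDW}.
\begin{description}
\item[(TC)] For all unit vectors $e\in\R^d$, integers $p\ge1$ and $a\in\{0,1\}$, we have $\Lp{\ip{e}{X}}{p}\le\nu\sqrt p$ and $\Lp{Y(a)}{p}\le\sqrt p$.
\item[(FI)] The Fisher information satisfies $\lambda_{\min}(\J)\ge\gamma>0$.
\end{description}
Our bounds depend on the two scale-free quantities
\[
\kappa=\nu^2/\gamma\ \ge2\qquad\text{and}\qquad \Lambda=\Lp{e^{|\ip{X}{\beta^*}|}}{8}.
\]
The paper~\cite{SMDW} also assumes strict overlap, which we do not need:
\begin{description}
\item[(SO)] Almost surely, $\pi^*(X)\in[\pi_{\min},1-\pi_{\min}]$.
\end{description}
Under (SO) we have $\Lambda\le1/\pi_{\min}$. Without it, $\gamma\en{\beta^*}^2\le{\beta^*}^\top\J\beta^*\le\sup_tt^2e^{-|t|}<1$, and hence
\begin{equation}\label{eq:beta}
\nu\en{\beta^*}\le\sqrt\kappa\qquad\text{and}\qquad\Lambda\le e^{C\kappa}.
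\end{equation}
Here we used the consequence $\E e^{|\ip{X}{\Delta}|}\le2e^{C\nu^2\en{\Delta}^2}$ of (TC), valid for all $\Delta\in\C^d$. In particular, our results cover Gaussian covariates, for which (SO) fails unless $\beta^*=0$.

\section{Main results}\label{sec:main}

We first define the estimator and give its non-asymptotic decomposition. We then turn to inference, and finally to the minimax risk for arbitrary $(n,d)$.

\subsection{A high-order debiased estimator}

Fix a vector $\beta_0\in\R^d$ and a symmetric matrix $\M$, and write $\pi_0=\pi(\cdot\,;\beta_0)$. For $\Delta\in\C^d$, define
\begin{align*}
\psi(z,\Delta)&=x\big\{a(1-\pi_0(x))e^{-\ip{x}{\Delta}}-(1-a)\pi_0(x)\big\},\\
g(z,\Delta)&=\Delta+\M\psi(z,\Delta),\\
f(z,\Delta)&=ay\big(1+e^{-\ip{x}{\beta_0+\Delta}}\big)-(1-a)y\big(1+e^{\ip{x}{\beta_0+\Delta}}\big).
\end{align*}
The function $\psi$ is a weighted calibration equation, of the kind used in~\cite{IR14,Tan20}. Unlike the logistic score, it is an entire function of $\Delta$. At $\Delta^*=\beta^*-\beta_0$, it satisfies
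\begin{equation}\label{eq:psistar}
\psi(z,\Delta^*)=\frac{\pi_0(x)}{\pi^*(x)}\,(a-\pi^*(x))\,x .
\end{equation}
Consequently, the maps $u^*=\E g(Z,\cdot)$ and $v^*=\E f(Z,\cdot)$ satisfy
\begin{equation}\label{eq:fixed}
u^*(\Delta^*)=\Delta^*\qquad\text{and}\qquad v^*(\Delta^*)=\tau^*.
\end{equation}

We now expand this fixed point problem in a series. Let $u$ and $v$ be power series in $\Delta$, with values in $\C^d$ and $\C$ respectively. The equation $\Delta=t\,u(\Delta)$ has a unique formal solution $\Delta_u(t)$ with $\Delta_u(0)=0$. Define $F_k$ by
\begin{equation}\label{eq:Fk}
v(\Delta_u(t))=\sum_{k\ge0}t^kF_k(u,v).
\end{equation}
Thus $F_0=v(0)$, $F_1=Dv(0)u(0)$ and $F_2=Dv(0)Du(0)u(0)+\frac12D^2v(0)[u(0),u(0)]$. In general, $F_k$ is a homogeneous polynomial of degree $k+1$ in the Taylor coefficients of $(u,v)$ of order at most $k$. Let $\mathsf F_k$ be its symmetric $(k+1)$-linear form, and let $\phi(z)=(g(z,\cdot),f(z,\cdot))$. For a set $I$ of $m$ observations, the $U$-statistic
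\begin{equation}\label{eq:Fhat}
\widehat F_k=\binom{m}{k+1}^{-1}\sum_{\{i_0,\dots,i_k\}\subseteq I}\mathsf F_k\big[\phi(Z_{i_0}),\dots,\phi(Z_{i_k})\big]
\end{equation}
is unbiased for $F_k(u^*,v^*)$. Note that $\widehat F_0$ is the IPW estimator based on $\beta_0$.

Split the sample into folds $I_1,I_2,I_3$ whose sizes differ by at most one, and let $K=\lceil\log_2n\rceil$.
\begin{description}
\item[Stage I:] Let $\beta_0$ be the logistic maximum likelihood estimate on $I_1$.
\item[Stage II:] Let $\M=\Jh^{-1}$, where $\Jh=|I_2|^{-1}\sum_{i\in I_2}\pi_0(X_i)(1-\pi_0(X_i))X_iX_i^\top$.
\item[Stage III:] Compute $\widehat\tau^{(3)}=\sum_{k=0}^K\widehat F_k$ on $I_3$.
\end{description}
If $\beta_0$ or $\M$ is not well defined, set $\widehat\tau^{(3)}=0$. Rotating the roles of the folds gives $\widehat\tau^{(1)}$ and $\widehat\tau^{(2)}$. The estimator is
\[
\tho=\sum_{j=1}^3\frac{|I_j|}{n}\,\widehat\tau^{(j)}.
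\]
It does not use the values of $\nu$, $\gamma$ or $\Lambda$.

\subsection{A decomposition result at linear sample size}

We require that, for a sufficiently large universal constant $C$,
\begin{equation}\label{eq:n}
n\ge C\kappa^4(d+\log n).
\end{equation}

\begin{theorem}\label{thm:main}
Assume (TC), (FI) and~\eqref{eq:n}. There is an event $\Ev$ with $\P(\Ev^c)\le Ce^{-cn/\kappa^4}\le1/n$ such that
\begin{equation}\label{eq:main}
\sqrt n\,\big(\tho-\tau^*\big)=\bar W_n+H_n,\qquad\text{where}\qquad
\E\big[H_n^2\,\mathbf 1_{\Ev}\big]\le C\Lambda^2\kappa^8\,\frac dn .
\end{equation}
\end{theorem}
\noindent The proof is in Section~\ref{sec:pfmain}.

\medskip
To compare with~\cite{SMDW}, treat $\kappa$ as a constant. Their Theorem~1 gives IPW a bias term of order $d/\sqrt n$. Their Theorem~2 removes this term and leaves a remainder of order $\sqrt{d/n}+d^{3/2}/n+d^3/n^2$, times logarithmic factors. Both theorems assume (SO) and $n\gtrsim d^{4/3}$. In~\eqref{eq:main} only the term $\sqrt{d/n}$ is left. Hence $\tho$ is $\sqrt n$-consistent for all $d\le cn/\kappa^4$, which proves their conjecture. In one respect our statement is weaker: it controls $H_n$ in mean square, whereas their bounds depend polylogarithmically on the failure probability.

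The remaining term cannot be removed by any method.

\begin{proposition}\label{prop:sharp}
Let $1\le d\le n$. For every estimator $\widehat\tau$, there is a distribution with $X\sim\Nor(0,I_d)$ and $\pi^*\equiv1/2$, satisfying (TC) with $\nu=1$, under which
\[
\P\Big(\big|\sqrt n(\widehat\tau-\tau^*)-\bar W_n\big|\ge c\sqrt{d/n}\Big)\ge\frac12 .
\]
\end{proposition}

The sum~\eqref{eq:Fhat} has superpolynomially many terms when $k\asymp\log n$, but it can be approximated by color-coding~\cite{AYZ95}.

\begin{proposition}\label{prop:comp}
In the setting of Theorem~\ref{thm:main}, there is a randomized implementation of Stage~III that uses $n^{O(1)}$ arithmetic operations and evaluations of $\exp$, and whose output also satisfies~\eqref{eq:main}.
\end{proposition}
\noindent Both propositions are proved in Appendix~\ref{app:props}.

\subsection{High-dimensional asymptotic normality and inference}

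Now let the distribution vary with $n$. To estimate the variance, set
\[
\widehat\theta=-\frac1{|I_2|}\sum_{i\in I_2}\nabla_\Delta f(Z_i,0),\qquad
\widehat W(z)=f(z,0)-(a-\pi_0(x))\,\widehat\theta^\top\M x,
\]
and let $\widehat V_n^2$ be the empirical variance of $\{\widehat W(Z_i)\}_{i\in I_3}$.

\begin{corollary}\label{cor:clt}
Assume (TC) and (FI). If $\Lambda^4\kappa^8d/n\to0$ and $\liminf\bar v>0$, then both $\sqrt n(\tho-\tau^*)/\bar v$ and $\sqrt n(\tho-\tau^*)/\widehat V_n$ converge in distribution to $\Nor(0,1)$.
\end{corollary}
\noindent The proof is in Appendix~\ref{app:clt}.

\medskip
For bounded $\kappa$, the condition is $d=o(n)$ by~\eqref{eq:beta}. By Proposition~\ref{prop:sharp}, this is also necessary for any estimator to have the linear term $\bar W_n$ with a uniformly vanishing remainder. If $\kappa$ and $1/\pi_{\min}$ are allowed to grow like $n^{o(1)}$, as in~\cite{SMDW}, then $d\le n^{1-\zeta}$ suffices for any fixed $\zeta>0$.

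\subsection{The minimax risk in all dimensions}

Let $\mathcal P_d(\kappa)$ be the class of unconfounded distributions with a logistic propensity score that satisfy (TC) with $\nu=1$ and (FI) with $\gamma=1/\kappa$. Define
\[
\mathcal R_{n,d}(\kappa)=\inf_{\widehat\tau}\sup_{\mathcal P_d(\kappa)}\Lp{\widehat\tau-\tau^*}{2}
\qquad\text{and}\qquad \ell=\log(2+d/n).
\]

\begin{theorem}\label{thm:minimax}
There is a universal constant $\kappa_0$ such that the following hold for all $\kappa\ge\kappa_0$.
\begin{enumerate}
\item[(a)] If $d\le cn/\kappa^4$, then $cn^{-1/2}\le\mathcal R_{n,d}(\kappa)\le C_\kappa n^{-1/2}$.
\item[(b)] For all $n$ and $d$, we have $\mathcal R_{n,d}(\kappa)\le C_\kappa\,n^{-c_\kappa/\ell}$.
\item[(c)] Let $\epsilon>0$, $d\ge(1+\epsilon)n$ and $n\ge n_0(\epsilon)$. For every estimator $\widehat\tau$, some distribution in $\mathcal P_d(\kappa)$ satisfies
\[
\P\Big(|\widehat\tau-\tau^*|\ge c\,n^{-1/(2+c_\epsilon\ell)}\Big)\ge\frac14 .
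\]
For any $\pi_{\min}<1/2$, the distribution can also be required to satisfy (SO), if the threshold is multiplied by $c_{\pi_{\min}}/\sqrt{\log n}$.
\end{enumerate}
\end{theorem}
\noindent Sections~\ref{sec:pfupper} and~\ref{sec:pflower} contain the proof.

\medskip
Parts (a) and (c) show that the threshold for $\sqrt n$-consistency is linear, with or without (SO). Parts (b) and (c) show that $\mathcal R_{n,d}(\kappa)\to0$ if and only if $d\le n^{1+o(1)}$.

The constant in (a) must depend on $\kappa$. To see this, fix $r\in(0,1)$, and replace each observation from a distribution in (c), with probability $1-r$, by one with $X=0$, $Y(0)=Y(1)=0$ and a fair coin for $A$. This multiplies $\J$ and $\tau^*$ by $r$. With probability tending to one, $n$ such observations can be simulated from $\lceil2rn\rceil$ original ones. Taking $r=\kappa_0/\kappa$ and $\epsilon=1$ shows that $\sqrt n$-consistency already fails for $d\ge5\kappa_0n/\kappa$.

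\section{Discussion}\label{sec:disc}

With a logistic propensity score and no outcome model, the parametric rate is attainable for $d$ up to a constant multiple of $n$, and the classical linear expansion is attainable exactly when $d=o(n)$. Three questions remain.
\begin{itemize}
\item We locate the critical ratio $d/n$ between $c/\kappa^4$ and $C/\kappa$, and we determine the exponent for $d>n$ only up to constants. Exact values, like those of~\cite{Lu26} for the linear model, would need a finer argument.
\item We do not prove exponential tail bounds for $H_n$, or a limit law when $d/n$ tends to a positive constant.
\item The running time in Proposition~\ref{prop:comp} is a polynomial of high degree. We have not studied the numerical performance of the estimator or of its low-order truncations.
\end{itemize}

\section{Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:minimax}}\label{sec:proofs}

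The estimator $\tho$ is unchanged when $X$ is rescaled, so we take $\nu=1$ and $\gamma=1/\kappa$ from now on.

\subsection{Variance of high-order $U$-statistics}

Given i.i.d.\ vectors $\phi_1,\dots,\phi_m$ and a polynomial $p$ of degree at most $m$, let $\widehat p$ be the unbiased estimator of $p(\E\phi_1)$ obtained by replacing each homogeneous part of $p$ by its $U$-statistic, as in~\eqref{eq:Fhat}. The next lemma bounds the variance of $\widehat p$ using only a bound on $p$ over a complex ball. It combines two classical isometries, for degenerate $U$-statistics~\cite{DM83} and for the Bargmann--Fock space~\cite{Bar61}. Both carry the same factor $j!$ at order $j$, and this factor cancels.

\begin{lemma}\label{lem:fock}
Let $\phi_1,\dots,\phi_m$ be i.i.d.\ in $\R^N$, with mean $\bar\phi$ and covariance $LL^\top$, where the real matrix $L$ has full column rank. Let $\xi$ be a standard complex Gaussian vector, and let $\|\cdot\|$ be a norm on $\C^N$ such that
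\begin{equation}\label{eq:width}
\|Lb\|\le\sigma\en{b}\ \text{ for all complex }b,\qquad\text{and}\qquad\E\|L\xi\|\le\sigma\sqrt d .
\end{equation}
Suppose that $p$ has degree $D\le m$, and that $|p(\bar\phi+h)|\le B$ whenever $\|h\|\le1$. Then $\widehat p=p(\bar\phi)+\sum_{j=1}^DU_j$, where the $U_j$ are centered and uncorrelated, $U_1=m^{-1}\sum_iDp(\bar\phi)[\phi_i-\bar\phi]$, and
\begin{equation}\label{eq:Uj}
\E|U_j|^2\le B^2\Big(\frac{C\sigma^2}{m}\Big)^j(d+j)^{j-1}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\phi_i=\bar\phi+L\zeta_i$, where $\zeta_i$ is centered with identity covariance. Decompose $p(\bar\phi+h)=\sum_jp_j(h)$ into homogeneous parts, and let $T_j$ be the symmetric tensor with $q_j(b):=p_j(Lb)=T_j[b,\dots,b]$. Expanding each $U$-statistic by multilinearity gives the stated decomposition, with
\[
U_j=\binom mj^{-1}\sum_{i_1<\dots<i_j}T_j[\zeta_{i_1},\dots,\zeta_{i_j}].
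\]
Summands with different index sets are uncorrelated. Hence $\E|U_j|^2=j!\,\|T_j\|_{\mathrm{HS}}^2/(m)_j$, where $(m)_j=j!\binom mj\ge(m/e)^j$.

The monomials $\xi^\alpha$ are orthogonal, with $\E|\xi^\alpha|^2=\alpha!$. It follows that $\E|q_j(\xi)|^2=j!\,\|T_j\|^2_{\mathrm{HS}}$ and $\E\en{\nabla q_j(\xi)}^2=j\,\E|q_j(\xi)|^2$. Therefore
\begin{equation}\label{eq:iso}
\E|U_j|^2=\frac{\E\en{\nabla q_j(\xi)}^2}{j\,(m)_j}.
\end{equation}

Cauchy's estimate for $t\mapsto p(\bar\phi+th)$ gives $|p_j(h)|\le B\|h\|^j$ for all $h$. A second application, on a circle of radius $\|h\|/j$, gives $|Dp_j(h)[w]|\le ejB\|h\|^{j-1}\|w\|$. Thus $\en{\nabla q_j(\xi)}\le ejB\sigma\|L\xi\|^{j-1}$. The map $\xi\mapsto\|L\xi\|$ is $\sigma$-Lipschitz, so Gaussian concentration and~\eqref{eq:width} yield $\E\|L\xi\|^{2j-2}\le\{C\sigma^2(d+j)\}^{j-1}$. Substituting in~\eqref{eq:iso} proves~\eqref{eq:Uj}.
\end{proof}

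We apply the lemma to Taylor coefficients. For a power series $u(\Delta)=\sum_ku_k[\Delta,\dots,\Delta]$ with symmetric $u_k$, let $\tn u=\sum_k\op{u_k}$, where the operator norms are taken over complex unit vectors. Since $k2^{1-k}\le1$, we have
\begin{equation}\label{eq:tn}
\en{u(\Delta)}\le\tn u\quad\text{and}\quad\op{Du(\Delta)}\le\tn u\qquad\text{whenever }\en\Delta\le1/2 .
\end{equation}

\begin{lemma}\label{lem:width}
Fix $\beta_0$, $\M$ and $r,s>0$. Let $y_0=\Lp{Ye^{|\ip{X}{\beta_0}|}}{4}$, and define
\[
\|(u,v)\|=\frac{\tn u}{r}+\frac{\tn v}{s},\qquad \sigma=C\Big(\frac{\op\M}{r}+\frac{y_0}{s}\Big).
\]
Then $\tn{u^*}\le1+C\op\M$ and $\tn{v^*}\le Cy_0$. Moreover, $\|\E[w(Z)\phi(Z)]\|\le\sigma$ for every centered $w$ with $\Lp w2\le1$. For every $K$, the vector of Taylor coefficients of $\phi(Z)$ of order at most $K$ satisfies~\eqref{eq:width}.
\end{lemma}
\noindent This lemma is proved in Appendix~\ref{app:width}.

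\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:pfmain}

The first two stages need only reach a small constant accuracy, as guaranteed by the following lemma.

\begin{lemma}\label{lem:pilot}
Fix $\epsilon_0\in(0,1/2]$, and suppose that $n\ge C_{\epsilon_0}\kappa^4d$. There is an event $\Ev_3$, determined by the folds $I_1$ and $I_2$, with $\P(\Ev_3^c)\le C\exp(-c_{\epsilon_0}n/\kappa^4)$, on which $\beta_0$ and $\M$ are well defined and
\[
\en{\Delta^*}\le\epsilon_0/\kappa,\qquad\op{\Jh-\J}\le\epsilon_0/\kappa .
\]
Moreover, $\E\big[(\en{\Delta^*}^2+\op{\Jh-\J}^2)\mathbf 1_{\Ev_3}\big]\le C\kappa^2d/n$.
\end{lemma}
\noindent Its proof is in Appendix~\ref{app:pilot}. We take $\epsilon_0$ to be a small universal constant. We condition on the first two folds and assume that $\Ev_3$ holds, so that $\op\M\le2\kappa$ and, by H\"older's inequality, $y_0\le C\Lambda$. Write $m=|I_3|$ and $\phi^*=(u^*,v^*)$.

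\paragraph{Contraction near the population map.}
We have $Du^*(\Delta)=\M(\Jh-\Hm(\Delta))$, where
\[
\Hm(\Delta)=\E\big[\pi^*(X)(1-\pi_0(X))e^{-\ip X\Delta}XX^\top\big].
\]
The bounds $|e^{-\ip x\Delta}-1|\le|\ip x\Delta|e^{|\ip x\Delta|}$ and $|\pi_0(x)-\pi^*(x)|\le|\ip{x}{\Delta^*}|$, together with (TC), give
\begin{equation}\label{eq:H}
\op{\Hm(\Delta)-\J}\le C(\en\Delta+\en{\Delta^*})\qquad\text{for complex }\Delta\text{ with }\en\Delta\le1 .
\end{equation}
Let $\rho=16\epsilon_0/\kappa$, and let $\mathbb B$ be the closed ball of radius $\rho$ about the origin of $\C^d$. For small $\epsilon_0$ we have $\rho\le1/2$, and $\op{Du^*}\le C\epsilon_0\le1/8$ on $\mathbb B$. By~\eqref{eq:fixed}, it follows that $\en{u^*(0)}\le\frac98\en{\Delta^*}\le\rho/8$.

Use the norm of Lemma~\ref{lem:width} with $r=\rho/8$ and $s=\Lambda$, so that $\sigma\le C\kappa^2$. Suppose that $\|(u,v)-\phi^*\|\le1$. By~\eqref{eq:tn}, we have $\en{u(0)}\le\rho/4$ and $\op{Du}\le1/4$ on $\mathbb B$. Also $|v|\le B:=C\Lambda$ on $\mathbb B$. For every complex $t$ with $|t|\le2$, the map $tu$ therefore sends $\mathbb B$ into itself and is $\frac12$-Lipschitz. Its fixed point is a uniform limit of iterates. It is thus holomorphic in $|t|<2$, and its Taylor series is $\Delta_u(t)$. Cauchy's estimate in~\eqref{eq:Fk} now gives
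\begin{equation}\label{eq:Fbound}
|F_k(u,v)|\le B\,2^{-k}\qquad\text{whenever }\|(u,v)-\phi^*\|\le1 .
\end{equation}
Set $\Phi=\sum_{k\ge0}F_k$ and $p=\sum_{k\le K}F_k$. On this unit ball, $\Phi(u,v)$ is the value of $v$ at the fixed point of $u$ in $\mathbb B$, and
\begin{equation}\label{eq:trunc}
|p|\le2B,\qquad|\Phi-p|\le B/n .
\end{equation}
By~\eqref{eq:fixed} we have $\Phi(\phi^*)=\tau^*$. Hence $|p(\phi^*)-\tau^*|\le B/n$.

\paragraph{Terms of order two and higher.}
The polynomial $p$ has degree $K+1$ and depends only on Taylor coefficients of order at most $K$. Moreover, $\widehat\tau^{(3)}=\widehat p$. We may therefore apply Lemma~\ref{lem:fock}, using Lemma~\ref{lem:width} and~\eqref{eq:trunc}. Condition~\eqref{eq:n} ensures that $C\sigma^2(d+K+1)/m\le1/2$, so
\begin{equation}\label{eq:high}
\E\Big(\sum_{j\ge2}U_j\Big)^2\le4B^2\Big(\frac{C\sigma^2}m\Big)^2\sum_{j\ge2}(d+j)\,2^{-(j-2)}\le\frac{C\Lambda^2\kappa^8d}{n^2}.
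\end{equation}

\paragraph{The linear term.}
The term $U_1$ is the average over $I_3$ of $W_K(z):=Dp(\phi^*)[\phi(z)-\phi^*]$. Let $w$ be centered with $\Lp w2\le1$, and let $h=\E[w(Z)\phi(Z)]$, so that $\|h\|\le\sigma$. Then $Dp(\phi^*)[h]=\E[wW_K]$.

To find the derivative of $\Phi$ in the direction $h$, we differentiate the fixed point equation. Direct calculation gives $I-Du^*(\Delta^*)=\M\Hm_*$ with $\Hm_*=\Hm(\Delta^*)$, and $Dv^*(\Delta^*)=-\theta^\top$. By~\eqref{eq:H}, the matrix $\Hm_*$ is invertible with $\op{\Hm_*^{-1}}\le2\kappa$. We obtain $D\Phi(\phi^*)[h]=\E[wW_\infty]$, where
\[
W_\infty(z)=f(z,\Delta^*)-\tau^*-\theta^\top\Hm_*^{-1}\psi(z,\Delta^*).
\]
Cauchy's estimate for $t\mapsto(\Phi-p)(\phi^*+th)$ on $|t|\le1/\sigma$, combined with~\eqref{eq:trunc}, gives $|\E[w(W_\infty-W_K)]|\le\sigma B/n$. Both $W_\infty$ and $W_K$ are centered, so taking the supremum over $w$ yields
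\[
\Lp{W_\infty-W_K}2\le C\Lambda\kappa^2/n .
\]
Next, by~\eqref{eq:W} and~\eqref{eq:psistar},
\[
W(z)-W_\infty(z)=(a-\pi^*(x))\,\theta^\top\Big\{\frac{\pi_0(x)}{\pi^*(x)}\Hm_*^{-1}-\J^{-1}\Big\}x .
\]
Here $\en\theta\le C$ and $|\pi_0(x)/\pi^*(x)-1|\le e^{|\ip x{\Delta^*}|}-1$. Also $\op{\Hm_*^{-1}-\J^{-1}}\le C\kappa^2\en{\Delta^*}$ by~\eqref{eq:H}. Hence $\Lp{W-W_\infty}2\le C\kappa^2\en{\Delta^*}$.

\paragraph{Combining the bounds.}
Together with~\eqref{eq:high} and the bias bound, these estimates show that on $\Ev_3$,
\[
\E\Big[\Big(\widehat\tau^{(3)}-\tau^*-\frac1m\sum_{i\in I_3}W(Z_i)\Big)^2\,\Big|\,(Z_i)_{i\in I_1\cup I_2}\Big]
\le\frac{C\Lambda^2\kappa^8d}{n^2}+\frac{C\kappa^4\en{\Delta^*}^2}{n}.
\]
By Lemma~\ref{lem:pilot}, the last term has expectation at most $C\kappa^6d/n^2$ on $\Ev_3$. The same bounds hold for the other two rotations, on events $\Ev_1$ and $\Ev_2$. With weights $|I_j|/n$, the three linear terms add up to $\bar W_n/\sqrt n$. Taking $\Ev=\Ev_1\cap\Ev_2\cap\Ev_3$ and applying the triangle inequality in $L^2$ proves the theorem. \qed

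\subsection{Proof of Theorem~\ref{thm:minimax}(a) and (b)}\label{sec:pfupper}

\paragraph{Part (a).}
Since $|\tau^*|\le2$, we may truncate $\tho$ to $[-2,2]$. For $n\ge C_\kappa$, condition~\eqref{eq:n} holds, and the upper bound follows from Theorem~\ref{thm:main}, the bound~\eqref{eq:beta} and $\bar v\le C(\Lambda+\kappa)$. For smaller $n$ it is trivial. For the lower bound, take $X\sim\Nor(0,I_d)$, $\pi^*\equiv1/2$, $Y(0)=0$ and an independent $Y(1)\sim\Nor(\pm1/(4\sqrt n),1/4)$. The two sample laws have Kullback--Leibler divergence $1/4$, so Le Cam's two-point method applies.

\paragraph{Part (b).}
No accurate preliminary estimate is available here. We take $\beta_0=0$ and $\M=I_d$, and compute $\widehat F_k$ on the whole sample. The series~\eqref{eq:Fk} need not converge at $t=1$, so we continue it analytically along $[0,1]$.

Define the convex function $\mathcal L(\Delta)=\frac12\E[Ae^{-\ip X\Delta}+(1-A)\ip X\Delta]$, which is minimized at $\beta^*$. Then
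\[
G(t,\Delta):=\Delta-tu^*(\Delta)=(1-t)\Delta+t\nabla\mathcal L(\Delta).
\]
For real $\Delta$ and a real unit vector $e$, the Cauchy--Schwarz inequality gives
\[
\kappa^{-2}\le\big(\E[\pi^*(X)\ip eX^2]\big)^2\le2\,e^\top\nabla^2\mathcal L(\Delta)e\cdot\E\big[e^{\ip X\Delta}\ip eX^2\big].
\]
So $\mathcal L$ is strictly convex, and $\nabla^2\mathcal L\succeq c_\kappa I$ on the real ball of radius $\sqrt\kappa$. For $t\in[0,1]$, the unique real zero $\Delta_t$ of $G(t,\cdot)$ minimizes $(1-t)\en\Delta^2/2+t\mathcal L(\Delta)$. Comparing with $\Delta_1=\beta^*$ shows that $\en{\Delta_t}\le\en{\beta^*}\le\sqrt\kappa$.

Fix $t_0\in[0,1]$, and let $Q=D_\Delta G(t_0,\Delta_{t_0})\succeq c_\kappa I$. By (TC), the first two derivatives of $G$ are bounded by $C_\kappa$ for complex $|t|\le2$ and $\en\Delta\le\sqrt\kappa+1$. Hence there are $\rho,\eta\in(0,1)$, depending only on $\kappa$, such that $\Delta\mapsto\Delta-Q^{-1}G(t,\Delta)$ is a contraction of the complex ball of radius $\rho$ about $\Delta_{t_0}$ whenever $|t-t_0|<\eta$. Its fixed point is holomorphic in $t$. For $t\in[0,1]$ the fixed point is real, so it equals $\Delta_t$. By the identity theorem, these local solutions agree where their discs overlap.

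Thus $F(t)=v^*(\Delta_t)$ extends holomorphically to the $\eta$-neighborhood of $[0,1]$, where $|F|\le C_\kappa$. It satisfies $F(1)=\tau^*$, and its Taylor coefficients at zero are $F_k(u^*,v^*)$.

We now change variables, as in Barvinok's interpolation method~\cite{Bar16}. Let $h=3/\eta$, $\alpha=1-e^{-h}$ and $\chi(z)=-h^{-1}\log(1-\alpha z)$. Then $\chi(0)=0$, $\chi(1)=1$, and the Taylor coefficients of $\chi$ are nonnegative. On the disc $|z|\le r:=(1+\alpha)/(2\alpha)$, we have $e^{-h}/2\le|1-\alpha z|\le2$ and $|\arg(1-\alpha z)|\le\pi/2$. So $\chi(z)$ lies within $2/h<\eta$ of $[0,1]$. Since $r>1$, the Taylor polynomial of degree $K$ of $F\circ\chi$, evaluated at $z=1$, is within $C_\kappa r^{-K}$ of $\tau^*$. This value equals $p(u^*,v^*)$, where
\[
p=\sum_{k=0}^K\omega_kF_k,\qquad\omega_k=\sum_{j\le K}[z^j]\,\chi(z)^k\in[0,1],
\]
and $[z^j]$ extracts the coefficient of $z^j$. Our estimator is $\widehat p=\sum_{k\le K}\omega_k\widehat F_k$.

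To bound its variance, use Lemma~\ref{lem:width} with the norm $\tn u+\tn v$, for which $\sigma\le C$. On the unit ball about $(u^*,v^*)$, we have $\tn u,\tn v\le C_1$. By~\eqref{eq:tn}, the map $tu$ is a contraction of the ball of radius $1/2$ for $|t|\le1/(2C_1)$. Hence $|F_k|\le C_1(2C_1)^k$ and $|p|\le C^{K+1}$ on this unit ball. For $K<n$, Lemma~\ref{lem:fock} gives
\[
\operatorname{var}(\widehat p)\le C^{2K+2}\sum_{j=1}^{K+1}\Big(\frac Cn\Big)^j(d+j)^{j-1}\le\frac Cn\,e^{C_2K\ell},
\]
where we may take $C_2\ge2$. Choose $K=\lfloor\log n/(2C_2\ell)\rfloor$. Then the variance is at most $Cn^{-1/2}$ and the bias is at most $C_\kappa n^{-c_\kappa/\ell}$. Since $\ell\ge\log2$, the claim follows. \qed

\subsection{Proof of Theorem~\ref{thm:minimax}(c)}\label{sec:pflower}

We construct two priors whose marginal likelihoods are explicit. They differ only through a rational function of the Gram matrix. We choose this function to be small on the spectrum of that matrix, while its value at zero determines the ATE.

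\paragraph{A rational function.}
Let $\delta=\sqrt{n/d}$, and fix $\epsilon'\in(0,1)$ with $1+\epsilon'<\sqrt{1+\epsilon}$. Set
\[
w_-=(1-(1+\epsilon')\delta)^2,\qquad w_+=(1+2\delta)^2,\qquad q=1-w_-/w_+ .
\]
Then $q\le12\delta$, and $q$ is bounded away from one in terms of $\epsilon$. Hence $q\le e^{-c_\epsilon\ell}$. Let
\[
k=\Big\lceil\frac{\log(16\sqrt n)}{\log(4e)+c_\epsilon\ell}\Big\rceil\qquad\text{and}\qquad\varrho=(4e)^{-k}.
\]
Then $k=O(\log n)$ and, after adjusting $c_\epsilon$,
\begin{equation}\label{eq:k}
\sqrt n\,\varrho q^k\le\frac1{16},\qquad\varrho\ge c\,n^{-1/(2+c_\epsilon\ell)} .
\end{equation}
With $b_j=j/k$ for $0\le j\le k$, the partial fraction expansion gives
\[
R(w):=\frac{\varrho\,(1-w/w_+)^k}{\prod_{j=1}^k(1+b_jw)}=\sum_{j=0}^k\frac{c_j}{1+b_jw},\qquad
c_j=\frac{\varrho\,(b_j+1/w_+)^k}{\prod_{l\ne j}(b_j-b_l)} .
\]
Since $\prod_{l\ne j}|b_j-b_l|=j!(k-j)!/k^k$, we have $\sum_j|c_j|\le\varrho\,4^kk^k/k!\le1$. Moreover, $\sum_jc_j=R(0)=\varrho$, and $|R|\le\varrho q^k$ on $[w_-,w_+]$.

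\paragraph{The distributions.}
Fix $\lambda\in(0,1]$ and a sign $\varsigma\in\{-1,1\}$. Define $\alpha,\alpha'\in\R^{k+1}$ by $\alpha_j=\lambda|c_j|^{1/2}$ and $\alpha_j'=-\varsigma\operatorname{sign}(c_j)|c_j|^{1/2}$. Write $s=2a-1$. For a matrix $U$ with columns $u_0=0,u_1,\dots,u_k\in\R^d$, let $P_{U,\varsigma}$ have density
\[
\frac1{\mathcal Z(U)}\exp\Big(-\tfrac12\en x^2-\tfrac12y^2-\tfrac12\en{U^\top x-\alpha s-\alpha'y}^2\Big)
\]
on $\R^d\times\{\pm1\}\times\R$. The normalizer $\mathcal Z(U)$ is bounded in $U$ and does not depend on $\varsigma$. By symmetry, $s$ is uniform. Let $V$ be the matrix with $V^\top(x,y)=U^\top x-\alpha'y$. Given $s$, the vector $(X,Y)$ is Gaussian, with covariance $(I+VV^\top)^{-1}\preceq I$ and mean $s(I+VV^\top)^{-1}V\alpha$. This mean has norm at most $\lambda/2$.

In particular, $X\mid s\sim\Nor(s\mu,\Sigma)$ for some $\mu$ and $\Sigma$. The propensity score is therefore exactly logistic, with $\beta^*=2\Sigma^{-1}\mu$. Given $(X,s)$, the outcome is Gaussian with mean ${\alpha'}^\top(U^\top X-\alpha s)/(1+\en{\alpha'}^2)$. We give $Y(0)$ and $Y(1)$ these conditional laws, independently of $A$ given $X$. The conditional treatment effect is then constant, and
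\begin{equation}\label{eq:tauLB}
\tau^*=\frac{2\varsigma\lambda\varrho}{1+\en{\alpha'}^2},\qquad\text{so that}\qquad\varsigma\tau^*\ge\lambda\varrho .
\end{equation}

Call $U$ \emph{good} if $\op U\le64$. For good $U$, we have $cI\preceq\Sigma\preceq I$ and $\en{\beta^*}\le C\lambda$. For a unit vector $e$, the Cauchy--Schwarz inequality gives
\[
\big(\E\ip eX^2\big)^2\le e^\top\J e\cdot\E\big[4e^{|\ip X{\beta^*}|}\ip eX^2\big],
\]
so $\J\succeq cI$. After dividing $X$ and $Y$ by a universal constant, $P_{U,\varsigma}$ thus belongs to $\mathcal P_d(\kappa_0)$ for a universal $\kappa_0$. This fixed rescaling changes only the constant in the final bound, so we ignore it below.

\paragraph{The prior.}
Draw $U$ from the law of independent columns $u_j\sim\Nor(0,b_jI_d/d)$, reweighted by $\mathcal Z(U)^n$. Then draw the data $(\Xm,\mathbf s,\mathbf y)\in\R^{n\times d}\times\{\pm1\}^n\times\R^n$ from $P_{U,\varsigma}^{\otimes n}$. The normalizers cancel in the joint density.

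Let $\mathbf r_j=\alpha_j\mathbf s+\alpha_j'\mathbf y$. Given the data, the columns $u_1,\dots,u_k$ are therefore independent Gaussians. The column $u_j$ has covariance $\Gamma_j=((d/b_j)I+\Xm^\top\Xm)^{-1}\preceq I/d$, and mean $\Gamma_j\Xm^\top\mathbf r_j$ of norm at most $\en{\mathbf r_j}/(2\sqrt d)$. Since $\E\en{\mathbf y}^2\le5n/4$, the matrix of means has expected squared Frobenius norm at most $9/8$. The centered matrix has expected operator norm at most $1+\sqrt{k/d}$. This follows from Jensen's inequality, after adding independent noise to make its entries i.i.d.\ $\Nor(0,1/d)$. Thus $\E\op U\le4$, and $U$ is good with probability at least $15/16$.

\paragraph{The two marginal laws.}
Let $\Sm=\Xm\Xm^\top/d$. For $u\sim\Nor(0,bI_d/d)$, Gaussian integration gives
\[
\E\exp\big(-\tfrac12\en{\Xm u-\mathbf r}^2\big)=\det(I+b\Sm)^{-1/2}\exp\big(-\tfrac12\mathbf r^\top(I+b\Sm)^{-1}\mathbf r\big).
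\]
Apply this to each column of $U$. The marginal density of the data is then a function of $(\Xm,\mathbf s)$ that does not involve $\varsigma$, multiplied by
\[
\exp\Big(-\tfrac12\mathbf y^\top\Omega\,\mathbf y+\varsigma\lambda\,\mathbf s^\top R(\Sm)\mathbf y\Big),\qquad
\Omega=I+\sum_j|c_j|(I+b_j\Sm)^{-1}\succeq I .
\]
So $(\Xm,\mathbf s)$ has the same law under both signs. Given $(\Xm,\mathbf s)$, the vector $\mathbf y$ has law $\Nor(\varsigma\lambda\Omega^{-1}R(\Sm)\mathbf s,\Omega^{-1})$. These two conditional laws are within total variation distance $\en{R(\Sm)\mathbf s}$. By~\eqref{eq:k}, this distance is at most $1/16$ when the spectrum of $\Sm$ lies in $[w_-,w_+]$.

To locate the spectrum, condition on $U$. The restriction of $\Xm$ to the orthogonal complement of $u_1,\dots,u_k$ is an $n\times(d-k)$ standard Gaussian matrix. Also, $\Xm=\mathbf s\mu^\top+\mathbf G\Sigma^{1/2}$ for a standard Gaussian $\mathbf G$. For an $n\times N$ standard Gaussian matrix with $N\ge n$, the smallest singular value is at least $\sqrt N-\sqrt n-t$, and the largest is at most $\sqrt N+\sqrt n+t$, each with probability at least $1-e^{-t^2/2}$~\cite[Theorem~6.1]{Wai19}. With $t=3$, the singular values of $\Xm$ thus lie in
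\[
\big[\sqrt{d-k}-\sqrt n-3,\ \ \sqrt d+\tfrac32\sqrt n+3\big]
\]
with probability at least $0.97$. For $n\ge n_0(\epsilon)$, this interval is contained in $[\sqrt{dw_-},\sqrt{dw_+}]$. The two marginal laws are therefore within total variation distance $1/8$.

When $\varsigma$ is uniform, every estimator consequently has the wrong sign with probability at least $7/16$. Discarding the matrices $U$ that are not good costs at most $1/16$. By~\eqref{eq:tauLB}, there are a good $U$ and a sign $\varsigma$ with $\P(|\widehat\tau-\tau^*|\ge\lambda\varrho)\ge3/8$. Taking $\lambda=1$ and using~\eqref{eq:k} proves the first claim.

\paragraph{Strict overlap.}
Let $b=\log\{(1-\pi_{\min})/\pi_{\min}\}$ and $\lambda=c\min\{1,b\}/\sqrt{\log n}$. For good $U$, we then have $\P(|\ip X{\beta^*}|>b)\le n^{-2}$. Condition the law of $X$ on $\{|\ip X{\beta^*}|\le b\}$, and keep all conditional laws given $X$. The new distribution satisfies (SO) and has the same ATE. The moments in (TC) grow by a factor of at most two, and $\J$ changes by $O(1/n)$, so the distribution remains in $\mathcal P_d(\kappa_0)$ for a suitable choice of the universal constants. The law of the sample changes by at most $1/n$ in total variation. The second claim follows. \qed

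\appendix

\section{Proofs of auxiliary lemmas}

\subsection{Proof of Lemma~\ref{lem:width}}\label{app:width}

By Minkowski's inequality, $\Lp{\ip eX}p\le\sqrt p$ also holds for complex unit vectors $e$ and integers $p\ge2$. Consider the Taylor coefficients of order $k$ of $\M\psi(Z,\cdot)$ and $f(Z,\cdot)$, viewed as multilinear forms. At unit vectors $e_0,\dots,e_k$, their moduli are at most
\[
\frac{|\ip{\M e_0}{X}|}{k!}\prod_{i=1}^k|\ip{e_i}X|\qquad\text{and}\qquad\frac{2|Y|e^{|\ip X{\beta_0}|}}{k!}\prod_{i=1}^k|\ip{e_i}X| .
\]
By H\"older's inequality, their $L^2$ norms are at most $\op\M a_k$ and $2y_0a_k$, where $a_k=(4k+4)^{(k+1)/2}/k!$. Note that $\sum_k(k+1)a_k<\infty$.

Summing over $k$ gives the bounds on $\tn{u^*}$ and $\tn{v^*}$. The term $\Delta$ in $g$ is not random, so the Cauchy--Schwarz inequality gives the bound on $\E[w\phi]$, with or without truncation at order $K$. Taking $w=\ip\zeta b$, with $\zeta$ as in the proof of Lemma~\ref{lem:fock}, gives the first condition in~\eqref{eq:width}.

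For the second condition, each coefficient of order $k$ of $L\xi$ is a Gaussian multilinear form in at most $k+1$ arguments. At fixed unit vectors, its standard deviation is at most $\op\M a_k$ or $2y_0a_k$. The unit sphere of $\C^d$ has a $\frac1{2(k+1)}$-net with at most $(4k+5)^{2d}$ points. The operator norm of the form is at most twice its maximum over tuples of net points. By the Gaussian maximal inequality, the expected operator norm is thus at most $C\sqrt{d(k+1)\log(4k+5)}\le C(k+1)\sqrt d$ times that standard deviation bound. Summing over $k$ completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:pilot}}\label{app:pilot}

We use two standard bounds~\cite{Ver12,Wai19}. Let $V_1,\dots,V_m$ be i.i.d.\ vectors that satisfy the covariate condition in (TC) with $\nu=1$, and let $\omega=\sqrt{(d+t)/m}$. With probability at least $1-Ce^{-t}$,
\begin{equation}\label{eq:std}
\Big\|\frac1m\sum_iV_i-\E V_1\Big\|_2\le C\omega,\qquad
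\Big\|\frac1m\sum_iV_iV_i^\top-\E V_1V_1^\top\Big\|_{\mathrm{op}}\le C(\omega+\omega^2).
\end{equation}

Let $m=|I_1|$, let $\mathcal L_m$ be the average negative log-likelihood on $I_1$, and write $S=\nabla\mathcal L_m(\beta^*)$ and $w_i=\pi^*(X_i)(1-\pi^*(X_i))$. The function $l(s)=\log(1+e^s)$ satisfies $l''(s+t)\ge e^{-|t|}l''(s)$, as used in~\cite{Bach10}. Integrating twice, and using $e^{-|t|}+|t|-1\ge\min\{t^2,1\}/e$, we get
\begin{equation}\label{eq:rsc}
\mathcal L_m(\beta^*+\Delta)-\mathcal L_m(\beta^*)-\ip S\Delta\ge\frac1{em}\sum_{i\in I_1}w_i\min\{\ip{X_i}\Delta^2,1\}.
\end{equation}
Let $T=4\sqrt\kappa$. For a unit vector $u$, we have
\[
\E\big[w_i\min\{\ip{X_i}u^2,T^2\}\big]\ge\frac1\kappa-\frac{\E\ip{X_i}u^4}{4T^2}\ge\frac3{4\kappa}.
\]
By symmetrization and contraction, the supremum over $u$ of the deviation of the corresponding empirical mean has expectation at most $CT\sqrt{d/m}$. The summands are bounded by $T^2$. By the bounded differences inequality, this supremum is at most $1/(4\kappa)$ with probability at least $1-e^{-cm/\kappa^4}$. On this event, the right side of~\eqref{eq:rsc} is at least $\en\Delta^2/(6\kappa)$ for $\en\Delta\le1/T$. The design also has full rank, so $\mathcal L_m$ is strictly convex.

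By~\eqref{eq:std}, we have $\en S\le c\epsilon_0/\kappa^2$ with probability at least $1-C\exp(-c_{\epsilon_0}m/\kappa^4)$. Then $6\kappa\en S<1/T$. By convexity, the estimate $\beta_0$ exists, is unique, and satisfies $\en{\Delta^*}\le6\kappa\en S\le\epsilon_0/\kappa$.

Given the first fold, $\Jh$ has a mean $\J_0$ with $\op{\J_0-\J}\le C\en{\Delta^*}\le\epsilon_0/(2\kappa)$, provided the constant $c$ above is small. By~\eqref{eq:std}, we have $\op{\Jh-\J_0}\le\epsilon_0/(2\kappa)$ with probability at least $1-C\exp(-c_{\epsilon_0}n/\kappa^2)$. Let $\Ev_3$ be the intersection of these three events. The moment bound follows from $\E\en S^2\le Cd/n$ and from the conditional bound $\E\op{\Jh-\J_0}^2\le Cd/n$, which is obtained by integrating~\eqref{eq:std}. \qed

\section{Proof of Corollary~\ref{cor:clt}}\label{app:clt}

The scaling assumption implies~\eqref{eq:n} for large $n$, so $H_n\to0$ in probability. We have $\Lp W4\le C(\Lambda+\kappa)$, and hence $\E W^4/(n\bar v^4)\to0$. Lyapunov's theorem gives the first limit.

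Let $\omega=\sqrt{d/n}$. By Lemma~\ref{lem:pilot}, both $\en{\Delta^*}$ and $\op{\Jh-\J}$ are $O_{\P}(\kappa\omega)$. When $\en{\Delta^*}\le1$, H\"older's inequality gives, conditionally on the first fold,
\[
\Lp{f(Z,0)-f(Z,\Delta^*)}2+\en{\E\widehat\theta-\theta}\le C\Lambda\en{\Delta^*},\qquad
\E\en{\widehat\theta-\E\widehat\theta}^2\le C\Lambda^2\omega^2 .
\]
Therefore $\en{\M\widehat\theta-\J^{-1}\theta}=O_{\P}(\Lambda\kappa^3\omega)$. Using also $|\pi_0(x)-\pi^*(x)|\le|\ip x{\Delta^*}|$, we find that $\Lp{\widehat W-W-\tau^*}2=O_{\P}(\Lambda\kappa^3\omega)=o_{\P}(1)$, where the norm is taken over a fresh observation.

By Markov's inequality, the corresponding empirical norm on $I_3$ is also $o_{\P}(1)$. So $\widehat V_n$ differs by $o_{\P}(1)$ from the empirical standard deviation of $W$ on $I_3$. The square of the latter is $\bar v^2+O_{\P}(\Lp W4^2/\sqrt n)=\bar v^2+o_{\P}(1)$. Thus $\widehat V_n/\bar v\to1$ in probability, and Slutsky's lemma gives the second limit. \qed

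\section{Proofs of Proposition~\ref{prop:sharp} and Proposition~\ref{prop:comp}}\label{app:props}

\subsection{Proof of Proposition~\ref{prop:sharp}}

Let $Y(0)=Y(1)=(\ip\eta X+\varepsilon)/11$, with independent noise $\varepsilon\sim\Nor(0,1)$. Condition (TC) holds when $\en\eta\le10$. Here $\tau^*=0$, $\theta=\eta/11$ and $\J=I/4$. With $s_i=2A_i-1$, we have
\[
\bar W_n=\frac2{\sqrt n}\sum_is_iY_i-\frac2{11}\ip\eta S,\qquad\text{where}\quad S=\frac1{\sqrt n}\sum_is_iX_i\sim\Nor(0,I_d).
\]
Draw $\eta\sim\Nor(0,I_d/d)$. Given the data, $\ip\eta S$ is Gaussian with variance $S^\top(dI+\Xm^\top\Xm)^{-1}S$, where $\Xm$ is the design matrix. Since $d\le n$, this variance is at least $cd/n$ with probability at least $0.9$. On that event, any function of the data differs from $\bar W_n$ by at least $c\sqrt{d/n}$ with conditional probability at least $0.9$. Finally, $\P(\en\eta>10)\le0.01$. Hence some $\eta$ with $\en\eta\le10$ has the stated property. \qed

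\subsection{Proof of Proposition~\ref{prop:comp}}

Color-coding was used to evaluate low-degree estimators in~\cite{HS17}, and we follow that idea. Fix $k\le K$, and give each $i\in I_3$ an independent uniform color $c(i)\in\{0,\dots,k\}$. Call a set $S$ of $k+1$ indices \emph{colorful} if its colors are distinct. This event has probability $P_k=(k+1)!/(k+1)^{k+1}\ge e^{-k-1}$. Let $\mathsf F_k(S)$ be the summand in~\eqref{eq:Fhat}, and define
\[
\widetilde F_k=P_k^{-1}\binom m{k+1}^{-1}\sum_{S\text{ colorful}}\mathsf F_k(S).
\]
Given the data, $\widetilde F_k$ has mean $\widehat F_k$.

To compute it, work in the commutative algebra generated by $e_0,\dots,e_k$ with $e_j^2=0$. This algebra has dimension $2^{k+1}\le4n$. Put $(\widetilde u,\widetilde v)=\sum_{i\in I_3}e_{c(i)}\phi(Z_i)$. By multilinearity,
\[
F_k(\widetilde u,\widetilde v)=e_0\cdots e_k\,(k+1)!\sum_{S\text{ colorful}}\mathsf F_k(S).
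\]
The left side is the part of degree $k+1$ of $\widetilde v(\Delta)$, where $\Delta$ results from $k$ iterations of $\Delta\leftarrow\widetilde u(\Delta)$ started at zero. Exponentials of nilpotent elements are finite sums, and $d\le n$. The computation therefore takes $n^{O(1)}$ operations.

For the error, condition on the first two folds and assume that $\Ev_3$ holds. For any $S$ and $S'$, the expectation $\E[\mathsf F_k(S)\mathsf F_k(S')]$ is nonnegative. Indeed, by symmetry of the kernel, it is the second moment of $\E[\mathsf F_k(S)\mid Z_i,\ i\in S\cap S']$. It follows that $\E\widetilde F_k^2\le e^{2k+2}\E\widehat F_k^2$. Lemma~\ref{lem:fock} and~\eqref{eq:Fbound} give $\E\widehat F_k^2\le C\Lambda^2$.

Now replace each $\widehat F_k$ by the average of $\widetilde F_k$ over $n^5$ independent colorings. This changes $\widehat\tau^{(3)}$ by a quantity with mean square at most $C\Lambda^2e^{2K}/n^5\le C\Lambda^2/n^2$. The same holds for the other rotations, so the change is absorbed in~\eqref{eq:main}. \qed

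\end{document}
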